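\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{deff}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\M}{\mathbb M}
\newcommand{\Mult}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\GL}{\operatorname{GL}}

\title[The Brown--Pedersen conjectures for simple algebras]
{Universal cuts and the Brown--Pedersen conjectures for simple $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A weighted Leavitt path algebra is obtained by adjoining isomorphisms
universally, and for this reason its projective modules satisfy only the
relations prescribed by the graph. In this note we prove an analogous result for
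spectral projections. We show that cutting the spectrum of a self-adjoint
element of a $C^*$-algebra by a universal projection preserves $K_1$, as well as
an unstable obstruction to completing unimodular columns. Iterating such cuts, we
construct a separable simple $C^*$-algebra of real rank zero with trivial $K_1$
for which neither the multiplier algebra nor the corona algebra has real rank
zero. Thus two conjectures of Brown and Pedersen fail for simple algebras. The
construction also disproves Zhang's conjecture that every $K_1$-class of a unital
$C^*$-algebra of real rank zero is represented by a unitary of the algebra.
\end{abstract}

\maketitle

\section{Introduction}

A unital $C^*$-algebra has real rank zero, in the sense of Brown and
Pedersen~\cite{bp}, if each of its self-adjoint elements is a limit of invertible
self-adjoint elements. For a $\sigma$-unital algebra $A$ of real rank zero, to
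ask that the multiplier algebra $\Mult(A)$ have real rank zero is to ask for a
Weyl--von Neumann theorem with $A$ in place of the compact operators $\K$. Brown
and Pedersen made the following conjectures about such an algebra $A$.

\begin{enumerate}
\item[(BP1)] If $K_1(A)=0$, then $\Mult(A)$ has real rank zero.
\item[(BP2)] The corona algebra $\Mult(A)/A$ has real rank zero.
\end{enumerate}

Lin~\cite{lin93} proved (BP1) for algebras of stable rank one, which include all
AF algebras, and Zhang~\cite{zhang} proved it for purely infinite simple
algebras. In the presence of ideals the $K_1$-groups of the quotients give a
further obstruction, and non-simple counterexamples are known (see
Osaka~\cite{osaka}). This obstruction is absent for simple algebras, and to our
knowledge both conjectures have remained open in that case.

A related conjecture of Zhang predicts that $U(A)/U_0(A)\to K_1(A)$ is an
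isomorphism whenever $A$ is unital and has real rank zero. Lin~\cite{lin93} showed
that this map is injective. Ara, Goodearl, O'Meara and Raphael~\cite{agor} showed
that it is surjective if the monoid $\mathcal V(A)$ of finitely generated
projective modules is separative (see~\cite{abcpv} for a recent discussion of
this condition). Without real rank zero, simple algebras for which the map is not
surjective, respectively not injective, were constructed by
Villadsen~\cite{vil02} and Toms~\cite{toms}.

In this note we answer these questions in the negative. Our first main result
(Theorem~\ref{bpthm}) provides a separable, simple, unital, stably finite
$C^*$-algebra $S$ of real rank zero with $K_1(S)=0$ such that both (BP1) and
(BP2) fail for $S\otimes\K$. Our second main result (Theorem~\ref{zthm})
provides, for each $n\geq1$, a simple algebra of real rank zero having a
$K_1$-class which is not represented by any invertible $n\times n$ matrix.

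Our construction has an algebraic analogue in Hazrat's weighted Leavitt path algebras~\cite{haz}. He
obtains these algebras by a succession of Bergman's universal
constructions~\cite{berg}. As each step adds only the relation it is meant to
add, unstable phenomena survive to the end (Example~\ref{wlpa}). Ara and
Goodearl~\cite[Problem~7.6]{ag} asked whether such control persists after
$C^*$-completion. We establish it for a different universal step, the one that
leads to real rank zero. This step, which we call a \emph{cut}, adjoins a
projection separating the positive part of a self-adjoint element from its
negative part. In Section~\ref{seccut} we show that a cut preserves $K_1$ and an
unstable invariant of columns (Theorem~\ref{cutthm}). In Section~\ref{sectower}
we deduce that a separable simple unital algebra embeds in a simple algebra of
real rank zero with both of these intact (Theorem~\ref{embed}). The
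counterexamples follow in Section~\ref{secconj}.

Several tools are borrowed. The linearization is Higman's trick. Separating two
subspaces by a Hermitian form is a device from robust control theory
(see~\cite{ih}). The Baire category argument is a form of model-theoretic
forcing (see~\cite{model}). The algebras from which we start, and the use of
Euler classes to study them, are modelled on Villadsen's
work~\cite{vil99,vil02}.

\section{Preliminaries}

\subsection{$C^*$-algebras of real rank zero}
Homomorphisms and representations of unital algebras are unital. We write $x>0$
if $x$ is positive and invertible, and $x<0$ if $-x>0$. The positive and negative
parts of a self-adjoint element $h$ are $h_+$ and $h_-$, so that $h=h_+-h_-$. An
element is \emph{full} if it lies in no proper closed ideal. A non-unital algebra
has real rank zero if its unitization does. We use the following known facts.

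\begin{enumerate}
\item[(R1)] Real rank zero passes from $A$ to its hereditary subalgebras and to
$A\otimes\K$. An algebra of real rank zero has an approximate unit of
projections, and each of its self-adjoint elements is a limit of self-adjoint
elements with finite spectrum~\cite[\S\S2--3]{bp}.

\item[(R2)] If $I$ is a closed ideal of $E$, both $I$ and $E/I$ have real rank
zero, and $K_1(I)=0$, then $E$ has real rank zero~\cite[3.14--3.16]{bp}.

\item[(R3)] If $b$ is a positive element of a unital $C^*$-algebra $S$, then
$\Mult(\overline{bSb})$ is isomorphic to a corner of $\Mult(S\otimes\K)$. This is
Kasparov's stabilization theorem~\cite{kas} for the Hilbert module
$\overline{bS}$.
\end{enumerate}

\subsection{Unimodular columns and weighted graphs}
A rectangular matrix $G$ over a unital $C^*$-algebra $A$ is left invertible if
and only if $G^*G>0$. So this property is unaffected by passing to a larger
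$C^*$-algebra with the same unit.

\begin{lemma}\label{lift}
If $G_0$ and $G_1$ are joined by a path of left invertible $n\times m$ matrices
over $A$, then $G_1=wG_0$ for some $w$ in the identity component of $\GL_n(A)$.
In particular, if $G_0$ is invertible then so is every matrix on the path.
\end{lemma}
\begin{proof}
If $G'$ is close to $G$, then $w=1+(G'-G)(G^*G)^{-1}G^*$ is close to $1$ and
$wG=G'$. Now subdivide the path.
\end{proof}

\begin{deff}
A column $a\in A^k$ is \emph{properly completable} over $A$ if it is the first
column of some $g\in\GL_k(A)$ with $[g]=0$ in $K_1(A)$.
\end{deff}

\begin{example}\label{wlpa}
Let $k\geq2$ and give both structured edges of the following graph weight $k$.
\[
\xymatrix{u\ar@(lu,ld)_{\alpha_1,\dots,\alpha_k}
\ar[rr]^{\beta_1,\dots,\beta_k}&&v}
\]
In its weighted Leavitt path algebra $L$ we have $\sum_i\alpha_i^*\alpha_i=u$. So
$(\alpha_1,\dots,\alpha_k)^t$ is a left invertible column over $uLu$, and its
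cokernel is represented by $v$. By~\cite[Theorem~5.21]{haz},
$\mathcal V(L)=\langle u,v\mid ku=u+v\rangle$. Here $v\neq(k-1)u$, although the
two become equal after adding $u$. Thus the column is not the first column of an
invertible $k\times k$ matrix over $uLu$.
\end{example}

To disprove (BP1) and (BP2) we need a column of this kind over a simple algebra
of real rank zero, with the additional property that its entries are normal.

\section{Universal cuts}\label{seccut}

In this section $A$ is a unital $C^*$-algebra and $h\in A$ is self-adjoint.

\begin{deff}
The \emph{cut} of $A$ at $h$, denoted by $A^h$, is the universal unital
$C^*$-algebra generated by $A$ and a projection $p$ subject to
\[
ph_+=h_+,\qquad ph_-=0.
\]
\end{deff}

Thus a representation of $A^h$ consists of a representation $\pi$ of $A$ and a
projection $P$ with
\[
1_{(0,\infty)}(\pi(h))\leq P\leq 1_{[0,\infty)}(\pi(h)).
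\]
Every representation of $A$ extends, so $A\subseteq A^h$. The projection $p$
commutes with $h$ and $(2p-1)h=|h|$. Hence $h+\varepsilon(2p-1)$ is self-adjoint
and invertible for every $\varepsilon>0$.

\begin{example}
If $A=C[-1,1]$ and $h(t)=t$, then $A^h=C[-1,0]\oplus C[0,1]$. If $h=0$, then
$A^h$ is the unital free product of $A$ and $\mathbb C^2$. It is essential that
$p$ is not required to commute with $A$, even when $A$ is commutative: repeated
commutative cuts would make the spectrum totally disconnected and so destroy all
topological obstructions.
\end{example}

Put $B=C^*(1,h)\subseteq A$ and $D=C^*(1,h,p)\subseteq A^h$. Then $B=C(\sigma)$,
where $\sigma$ is the spectrum of $h$. Since $D=C^*(1,h+p)$, it is also the
algebra of continuous functions on a compact subset of $\mathbb R$. Consequently,
for $R=B$ and $R=D$, the group $\GL_m(R)$ is path connected and dense in
$\M_m(R)$.

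\begin{lemma}\label{states}
Let $\varphi$ and $\psi$ be states of $\M_n(A)$ and $\M_n(D)$ which agree on
$\M_n(B)$. Then they have a common extension to a state of $\M_n(A^h)$.
\end{lemma}
\begin{proof}
Realize $\varphi$ by a representation $\pi$ of $A$ and a vector
$(\xi_1,\dots,\xi_n)$, and $\psi$ by a representation $\rho$ of $D$ and a vector
$(\eta_1,\dots,\eta_n)$. By hypothesis,
\[
\langle f(\pi(h))\xi_j,\xi_i\rangle=\langle f(\rho(h))\eta_j,\eta_i\rangle
\]
for continuous $f$, and therefore for bounded Borel $f$. In particular the
components $\xi_i^0\in\ker\pi(h)$ and $\eta_i^0\in\ker\rho(h)$ of these vectors
have the same Gram matrix. Let $N$ be the span of all $\eta_i^0$ and
$\rho(p)\eta_i^0$. It is invariant under $\rho(p)$. After replacing $\pi$ by
$\pi\oplus\pi$, we can choose an isometry $U:N\to\ker\pi(h)$ with
$U\eta_i^0=\xi_i^0$. Extend $\pi$ to $A^h$ by
\[
\pi(p)=1_{(0,\infty)}(\pi(h))+U\rho(p)|_NU^*.
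\]
For continuous $f$ we obtain
\begin{align*}
\langle\pi(f(h)p)\xi_j,\xi_i\rangle
&=\langle(f1_{(0,\infty)})(\pi(h))\xi_j,\xi_i\rangle
 +f(0)\langle\rho(p)\eta_j^0,\eta_i^0\rangle\\
&=\langle\rho(f(h)p)\eta_j,\eta_i\rangle.
\end{align*}
As $B+Bp$ is dense in $D$, the vector state of $(\xi_1,\dots,\xi_n)$ extends
both $\varphi$ and $\psi$.
\end{proof}

The next lemma shows that left invertibility over $A^h$ can be witnessed over the
small algebra $B$.

\begin{lemma}\label{sep}
Let $x$ be an $n\times l$ matrix over $A$ and $y$ an $n\times m$ matrix over $D$.
Then $F=(x\;\,y)$ is left invertible if and only if there is a self-adjoint
$d\in\M_n(B)$ such that
\begin{equation}\label{form}
x^*dx>0\quad\text{and}\quad y^*dy<0.
\end{equation}
\end{lemma}
\begin{proof}
We may assume $l,m\geq1$, since otherwise $d=\pm1$ will do. If \eqref{form}
holds, then the block $x^*dx$ of $F^*dF$ is invertible and its Schur complement
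is at most $y^*dy<0$. So $F^*dF$ is invertible and $F$ is left invertible.

Conversely, let $F$ be left invertible. Then so are $x$ and $y$. Let
$e\in\M_n(A)$ and $f\in\M_n(D)$ be their range projections, and consider the sets
\begin{align*}
\mathcal C_1&=\{\varphi|_{\M_n(B)}\mid\varphi\text{ is a state of }\M_n(A),\
\varphi(e)=1\},\\
\mathcal C_2&=\{\psi|_{\M_n(B)}\mid\psi\text{ is a state of }\M_n(D),\
\psi(f)=1\}.
\end{align*}
They are convex and weak$^*$ compact. If they met, Lemma~\ref{states} would give
a representation of $A^h$ in which the ranges of $x$ and $y$ share a unit vector.
Then $F$ would have a nonzero kernel there, which is impossible. By the
Hahn--Banach theorem, and after adding a scalar, there are a self-adjoint
$d\in\M_n(B)$ and $\varepsilon>0$ such that $d$ takes values $\geq\varepsilon$ on
$\mathcal C_1$ and $\leq-\varepsilon$ on $\mathcal C_2$. This means that
$ede\geq\varepsilon e$ and $fdf\leq-\varepsilon f$, which gives \eqref{form}.
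\end{proof}

\begin{deff}
A \emph{coloured matrix} is a matrix over $A^h$ in which each column is labelled
by $A$ or by $D$ and has all its entries in that algebra. It is \emph{reduced} if
the columns labelled by $D$ have entries in $B$. In particular a reduced matrix
is a matrix over $A$. We write $F\sim F'$ if $F$ and $F'$ are joined by a path of
left invertible coloured matrices with fixed labels.
\end{deff}

\begin{proposition}\label{reduce}\hfill
\begin{enumerate}
\item For every left invertible coloured matrix $F$ there is a reduced matrix
$F'$ with $F\sim F'$.
\item If $F_0\sim F_1$ and both are reduced, then they are joined by a path of
left invertible matrices over $A$.
\end{enumerate}
\end{proposition}
\begin{proof}
After permuting columns, consider a path $F_s=(x_s\;\,y_s)$, $0\leq s\leq1$, of
left invertible matrices with $n$ rows, where $x_s$ is over $A$ and $y_s$ is over
$D$ and has $m\geq1$ columns. For (1) we take the constant path. Condition
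\eqref{form} is open in $(x,y,d)$ and convex in $d$. So Lemma~\ref{sep} and a
partition of unity give a continuous path $d_s$ satisfying \eqref{form} for
$F_s$.

Let $J\supseteq\sigma$ be a compact interval and extend $(t,s)\mapsto d_s(t)$ to
a continuous Hermitian matrix function on $J\times[0,1]$. The Hermitian matrices
with a repeated eigenvalue form a finite union of submanifolds of codimension at
least three. Hence, after a uniformly small perturbation, which preserves
\eqref{form}, we may assume that every $d_s(t)$ has $n$ distinct eigenvalues
(cf.~\cite{ce}). The eigenvectors of the $m$ lowest eigenvalues then span a
vector bundle over the square, which is trivial. Thus the corresponding spectral
projection is $q_s=v_sv_s^*$, where $v_s(t)$ is an $n\times m$ isometry depending
continuously on $(t,s)$. We restrict to $t\in\sigma$ and regard $v_s$ as a matrix
over $B$.

Each character of $B$ extends to $D$. So $y_s^*d_sy_s<0$ shows that, for
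$t\in\sigma$, the form $d_s(t)$ is negative definite on an $m$-dimensional
subspace. Its $m$ lowest eigenvalues are therefore negative, that is,
$v_s^*d_sv_s<0$. By Lemma~\ref{sep},
\begin{equation}\label{pathA}
s\longmapsto(x_s\;\,v_s)
\end{equation}
is a path of left invertible reduced matrices.

Now fix $s$ and drop it from the notation. Suppose that $y$ has entries in $R$,
where $R=B$ or $R=D$. We claim that $y$ is joined to $v$ by a path of matrices
$y'$ over $R$ with $y'^*dy'<0$. First move $y$ linearly to $y+vz$, with
$z\in\M_m(R)$ small, so as to make $v^*y$ invertible. Then
\[
y^*qdqy=(v^*y)^*(v^*dv)(v^*y)<0.
\]
Next put $y_\tau=(q+\tau(1-q))y$ for $0\leq\tau\leq1$. As $q$ commutes with $d$,
\[
y_\tau^*dy_\tau=(1-\tau^2)\,y^*qdqy+\tau^2\,y^*dy<0.
\]
This joins $y$ to $qy=v(v^*y)$. Finally join $v^*y$ to $1$ in $\GL_m(R)$. This
proves the claim, and $(x\;\,y')$ is left invertible throughout by
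Lemma~\ref{sep}.

The claim with $R=D$ gives (1). The claim with $R=B$ at $s=0$ and $s=1$, together
with \eqref{pathA}, gives (2).
\end{proof}

Let $A_0$ be the dense subalgebra of $A^h$ generated algebraically by $A$ and
$D$. Every matrix over $A_0$ is a Schur complement in a coloured matrix, as
follows.

\begin{lemma}\label{lin}
Every matrix $g$ over $A_0$ can be written as $g=f-cZ^{-1}b$, where $f$ and $b$
are matrices over $A$, the matrix $\binom cZ$ is coloured, and $Z$ is square and
invertible (possibly empty).
\end{lemma}
\begin{proof}
Matrices over $A$ have this form. The class of such matrices is closed under
sums, by taking the direct sum of the matrices $Z$. It remains to check closure
under left multiplication by a matrix $z$ over $A$ or over $D$. This follows from
\[
zg=-\begin{pmatrix}0&-z\end{pmatrix}
\begin{pmatrix}Z&0\\c&1\end{pmatrix}^{-1}
\begin{pmatrix}b\\f\end{pmatrix}.\qedhere
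\]
\end{proof}

We can now prove that a cut preserves the invariants we need.

\begin{theorem}\label{cutthm}
Let $A$ be a unital $C^*$-algebra and $h\in A$ be self-adjoint.
\begin{enumerate}
\item The map $K_1(A)\to K_1(A^h)$ is an isomorphism.
\item A column over $A$ which is properly completable over $A^h$ is properly
completable over $A$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Each class in $K_1(A^h)$ is represented by a matrix $g$ over $A_0$ which is
invertible over $A^h$. Write $g=f-cZ^{-1}b$ as in Lemma~\ref{lin}. Then
$F=\left(\begin{smallmatrix}f&c\\b&Z\end{smallmatrix}\right)$ and $Z$ are
invertible coloured matrices and $[g]=[F]-[Z]$. By Proposition~\ref{reduce}(1)
and Lemma~\ref{lift}, both $[F]$ and $[Z]$ come from $K_1(A)$. So the map is
surjective.

Let $u$ be an invertible matrix over $A$ with $[u]=0$ in $K_1(A^h)$. After
enlarging $u$ by an identity block, there is a piecewise linear path of
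invertible matrices from $u=g_0$ to $1=g_r$ whose vertices $g_j$ are over $A_0$.
Apply Lemma~\ref{lin} to each vertex and take the direct sum of the resulting
matrices $Z$. This gives $g_j=f_j-c_jZ^{-1}b$, with $Z$ and $b$ independent of
$j$ and $c_0=c_r=0$. Interpolating $(f_j,c_j)$ linearly, and scaling $b$ to zero
at the two ends, we get $u\oplus Z\sim1\oplus Z$. Choose a reduced $Z'\sim Z$. By
Proposition~\ref{reduce}(2) and Lemma~\ref{lift}, $u\oplus Z'$ and $1\oplus Z'$
are homotopic through invertible matrices over $A$. Thus $[u]=0$ in $K_1(A)$.

(2) Let $a\in A^k$, and let $(a\;\,g)\in\GL_k(A^h)$ have trivial $K_1$-class.
After a small perturbation $g$ is over $A_0$. Write $g=f-cZ^{-1}b$ and consider
the coloured matrices
\[
F=\begin{pmatrix}a&f&c\\0&b&Z\end{pmatrix},\qquad
G=\begin{pmatrix}a&c\\0&Z\end{pmatrix}.
\]
Here $F$ is invertible and $[F]=[Z]$ in $K_1(A^h)$. Choose reduced matrices
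$F'\sim F$ and $Z'\sim Z$. They are invertible over $A$. Let $G'$ be obtained
from $F'$ by deleting the middle block of columns. Deleting these columns along
the path gives $G'\sim G$. Scaling $c$ to zero gives
$G\sim a\oplus Z\sim a\oplus Z'$. Hence, by Proposition~\ref{reduce}(2) and
Lemma~\ref{lift}, there is an invertible matrix $w$ over $A$, homotopic to $1$,
with $wG'=a\oplus Z'$. Therefore
\[
wF'=\begin{pmatrix}a&g'&0\\0&b'&Z'\end{pmatrix}
\]
for some matrices $g'$ and $b'$ over $A$. Since $wF'$ and $Z'$ are invertible, so
is $(a\;\,g')$. Its class in $K_1(A^h)$ is $[F']-[Z']=[F]-[Z]=0$. By (1), its
class in $K_1(A)$ is zero.
\end{proof}

\section{Towers of cuts and simple algebras}\label{sectower}

Cutting repeatedly at a dense set of elements produces an algebra of real rank
zero. However, cuts create ideals, and Theorem~\ref{cutthm} gives no control over
quotients. We overcome this by choosing the cuts generically.

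In this section $W$ is a separable, simple, unital, infinite-dimensional
$C^*$-algebra and $H$ is a separable infinite-dimensional Hilbert space.

\begin{deff}
A \emph{tower} is a $C^*$-algebra $C\supseteq W$ obtained from $W$ by finitely
many successive cuts. A representation $\pi$ of a tower $C$ on $H$ is
\emph{rigid} if $\pi|_W$ is irreducible and each vector state of $\pi$ is the
only state of $C$ extending its restriction to $W$.
\end{deff}

\begin{lemma}\label{rigid}
Let $\pi$ be a rigid representation of a tower $C$.
\begin{enumerate}
\item If $\pi(c)\neq0$, then $c$ is full in $C$.
\item If $t\in C$ is self-adjoint and $\pi(t)$ is injective, then
$p\mapsto1_{(0,\infty)}(\pi(t))$ extends $\pi$ to a rigid representation of
$C^t$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $I$ be a proper closed ideal of $C$. As $W$ is simple and unital, it
embeds in $C/I$. So every state of $W$ extends to a state of $C$ vanishing on
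$I$. By rigidity all vector states of $\pi$ vanish on $I$, that is, $\pi(I)=0$.

(2) Let $\varphi$ be a state of $C^t$ which agrees on $W$, and hence on $C$, with
the vector state of $\xi\in H$. Let $(\rho,\eta)$ be its GNS representation. The
representation of $C$ on $N=\overline{\rho(C)\eta}$ is equivalent to $\pi$, with
$\eta$ corresponding to $\xi$. Thus $N$ is orthogonal to $\ker\rho(t)$, and so
$\rho(p)$ agrees on $N$ with $1_{(0,\infty)}(\rho(t))$. Hence $N$ is invariant
under $C^t$, and $\varphi$ is the vector state of $\xi$.
\end{proof}

\begin{lemma}\label{approx}
Let $\rho$ be a representation of a tower $C$ on $H$. There are towers $C_n$ with
rigid representations $\pi_n$, and a homomorphism
\[
\Psi:C\longrightarrow{\textstyle\prod_nC_n\big/\bigoplus_nC_n},
\]
equal to the diagonal map on $W$, such that $\pi_n(c_n)\to\rho(c)$ strongly
whenever $(c_n)$ lifts $\Psi(c)$.
\end{lemma}
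\begin{proof}
We use induction on the number of cuts. Every representation of $W$ on $H$ is
faithful and its image contains no nonzero compact operator. By Voiculescu's
theorem~\cite{voi}, any two such representations are approximately unitarily
equivalent. So for $C=W$ we take $C_n=W$ and let the $\pi_n$ be suitable unitary
conjugates of one irreducible representation.

Let now $\rho$ be a representation of $C^h$, and take $C_n$, $\pi_n$ and $\Psi$
for $\rho|_C$. Put $P=\rho(p)$ and let $(h_n)$ be a self-adjoint lift of
$\Psi(h)$. Recall that the strong topology is metrizable on bounded sets. By
Kaplansky's density theorem there are positive contractions $w_n\in W$ with
$\pi_n(w_n)\to P$ strongly. For $j\geq1$ define
\[
f_j(t)=\min(1,jt_+),\qquad g_j(t)=(1-j|t|)_+,
\]
and put $t_{n,j}=f_j(h_n)+g_j(h_n)w_ng_j(h_n)$. As $n\to\infty$, the operators
$\pi_n(t_{n,j})$ converge strongly to
\[
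f_j(\rho(h))+g_j(\rho(h))\,P\,g_j(\rho(h)).
\]
As $j\to\infty$, this converges strongly to
$1_{(0,\infty)}(\rho(h))+1_{\{0\}}(\rho(h))P=P$. So if $j_n\to\infty$
sufficiently slowly, the elements $t_n=t_{n,j_n}$ satisfy $\pi_n(t_n)\to P$
strongly.

Choose $\lambda_n\in[1/3,2/3]$ which is not an eigenvalue of $\pi_n(t_n)$. Let
$C_n'$ be the cut of $C_n$ at $t_n-\lambda_n$, with projection $p_n$, and extend
$\pi_n$ rigidly to $C_n'$ by Lemma~\ref{rigid}(2). In the commutative algebra
$C^*(1,t_n,p_n)$ we have $t_n\geq1/3$ where $p_n=1$, and $t_n\leq2/3$ where
$p_n=0$. Hence
\begin{equation}\label{est}
(p_n-t_n)^2\leq9\,(t_n-t_n^2)^2.
\end{equation}
Since $\pi_n(t_n-t_n^2)\to0$ strongly, it follows that $\pi_n(p_n)\to P$
strongly. By construction,
\[
t_n(h_n-1/j_n)_+=(h_n-1/j_n)_+,\qquad t_n(h_n+1/j_n)_-=0,
\]
and by \eqref{est} the same identities hold with $p_n$ in place of $t_n$. Thus
the class of $(p_n)$ in $\prod C_n'/\bigoplus C_n'$ satisfies the relations of
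the cut at $\Psi(h)$, and $\Psi$ extends to $C^h$. The elements $c$ such that the
required convergence holds for both $c$ and $c^*$ form a $C^*$-subalgebra
containing $C$ and $p$. This completes the induction.
\end{proof}

\begin{theorem}\label{embed}
Let $W$ be a separable, simple, unital, infinite-dimensional $C^*$-algebra. Then
$W$ embeds unitally in a separable simple $C^*$-algebra $S$ of real rank zero
such that
\begin{enumerate}
\item $K_1(W)\to K_1(S)$ is an isomorphism;
\item a column over $W$ which is properly completable over $S$ is properly
completable over $W$;
\item if $W$ has a tracial state, then so does $S$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\F$ be the universal unital $C^*$-algebra generated by $W$ and self-adjoint
contractions $z_1,z_2,\dots$, and put $\F_m=C^*(W,z_1,\dots,z_m)$. A \emph{model}
is a homomorphism $\psi$ from $\F$ to a tower which is the identity on $W$. It is
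given by an arbitrary choice of self-adjoint contractions $\psi(z_i)$. Let
$\Sigma$ be the closure of the set of seminorms $\nu_\psi=\|\psi(\cdot)\|$ in the
topology of pointwise convergence. This is a compact metrizable space of
$C^*$-seminorms. For $\nu\in\Sigma$, the algebra $S_\nu=\F/\ker\nu$ is separable
and contains $W$ unitally.

We make two observations about the following assertions:
\begin{itemize}
\item[$\circ$] a given element is at distance less than $\varepsilon$ from an
invertible self-adjoint element;
\item[$\circ$] a given element is full;
\item[$\circ$] two given matrices are invertible and have the same $K_1$-class;
\item[$\circ$] a given column is properly completable.
\end{itemize}
First, each assertion is witnessed by finitely many elements satisfying finitely
many strict norm inequalities. (Invertibility is witnessed by an approximate
inverse, and a homotopy by a sufficiently fine finite chain.) Witnesses in
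$S_\nu$ lift to $\F$, so the set of $\nu$ for which the assertion holds in
$S_\nu$ is open.

Second, let $U$ be a neighbourhood of $\nu_\psi$, and suppose that such an
assertion about the images of elements of $\bigcup_m\F_m$ holds in a tower $C$
containing $\psi(\F)$. Then it holds in $S_\nu$ for some $\nu\in U$. Indeed, for
large $m$, every model which agrees with $\psi$ on $\F_m$ defines a point of $U$.
We can redefine finitely many $\psi(z_i)\in C$ with $i>m$ so that the witnesses
lie in the image.

By Theorem~\ref{cutthm}, the conclusions (1) and (2) hold with any tower in place
of $S$. Since the $\nu_\psi$ are dense, the first observation shows that
\emph{every} $S_\nu$ satisfies (2) and the injectivity in (1). Every $S_\nu$ also
satisfies (3). For a tracial state $\tau$ of an algebra $A$ extends to $A^h$,
through the homomorphism $A^h\to\pi_\tau(A)''$ sending $p$ to
$1_{(0,\infty)}(\pi_\tau(h))$. So if $W$ has a tracial state, then each
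$\nu_\psi$ dominates a tracial state of $\F$, and by weak$^*$ compactness so does
each $\nu\in\Sigma$.

Fix a countable dense $*$-subalgebra $\mathcal D$ of $\bigcup_m\F_m$ over
$\mathbb Q(i)$. We show that each of the following countably many open conditions
on $\nu$ is dense. In each case we start from a model $\psi:\F\to C$ and a
neighbourhood $U$ of $\nu_\psi$.

\smallskip
(a) \emph{For self-adjoint $h\in\mathcal D$ and $r\geq1$: in $S_\nu$, $h$ is at
distance less than $1/r$ from an invertible self-adjoint element.} This holds in
the tower $C^{\psi(h)}$, so the second observation applies.

\smallskip
(b) \emph{For $g\in\M_n(\mathcal D)$: either some entry of $g^*g-1$ or $gg^*-1$
has seminorm greater than $1/(2n)$, or $g$ is invertible over $S_\nu$ and its
class comes from $K_1(W)$.} If $\nu_\psi$ fails the first alternative, then
$\psi(g)$ is invertible. Its class in $K_1(C)$ comes from $K_1(W)$, so the second
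observation applies.

\smallskip
(c) \emph{For $c=(b^*b-1/2)_+$ with $b\in\mathcal D$, and $r\geq1$: either
$\nu(c)<1/r$, or $c$ is full in $S_\nu$.} We may assume $\psi(c)\neq0$. Apply
Lemma~\ref{approx} to a faithful representation $\rho$ of $C$. Lifting each
$\Psi\psi(z_i)$ to a sequence of self-adjoint contractions defines models
$\psi_n:\F\to C_n$ such that $(\psi_n(x))$ lifts $\Psi\psi(x)$ for all $x\in\F$.
Therefore
\[
\limsup_n\|\psi_n(x)\|\leq\|\psi(x)\|=\|\rho\psi(x)\|
\leq\liminf_n\|\pi_n\psi_n(x)\|.
\]
So for large $n$ we have $\nu_{\psi_n}\in U$ and $\pi_n\psi_n(c)\neq0$. By
Lemma~\ref{rigid}(1), $\psi_n(c)$ is full in $C_n$, and the second observation
applies to $\psi_n$.

\smallskip
By Baire's theorem some $\nu$ satisfies all these conditions. Put $S=S_\nu$. By
(a), $S$ has real rank zero. Every unitary matrix over $S$ is a limit of matrices
over the image of $\mathcal D$, so (b) gives the surjectivity in (1). Finally,
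let $I$ be a nonzero closed ideal of $S$, and take $x\in I$ of norm one. Choose
$b\in\mathcal D$ with $\|b^*b-x^*x\|<1/4$ in $S$. Then the image of
$(b^*b-1/2)_+$ is a nonzero element of $I$, and it is full by (c). Thus $S$ is
simple.
\end{proof}

\section{The conjectures of Brown--Pedersen and Zhang}\label{secconj}

\subsection{Columns which are not properly completable}
We now construct the algebras $W$ to which Theorem~\ref{embed} will be applied.
Cohomology has integer coefficients, and $\iota$ denotes a generator of
$H^{2k-1}(S^{2k-1})$. A continuous map $a:X\to S^{2k-1}\subseteq\mathbb C^k$ is
regarded as a column over $C(X)$.

\begin{proposition}\label{seed}
Let $X$ be a finite connected CW complex, $k\geq2$, and $a:X\to S^{2k-1}$ a map
with $a^*\iota\neq0$. Then $C(X)$ embeds unitally in a separable, simple,
infinite-dimensional $C^*$-algebra $W$ with a tracial state such that $a$ is not
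properly completable over $W$. If $K^1(X)=0$, then $K_1(W)=0$.
\end{proposition}
\begin{proof}
Put $X_0=X$ and $X_{n+1}=X_n\times\mathbb{CP}^{2^nk}$. Let $\theta$ be the
trivial line bundle and $\zeta_n$ the hyperplane bundle of $\mathbb{CP}^{2^nk}$.
We suppress pullbacks along coordinate projections. Choose points $x_n\in X_n$
such that, for every $m$, the projections of the $x_n$ with $n\geq m$ are dense
in $X_m$. Define bundles $E_n$ of rank $2^n$ over $X_n$ by
\[
E_0=\theta,\qquad E_{n+1}=E_n\oplus\big((E_n)_{x_n}\otimes\zeta_n\big).
\]
Let $A_n$ be the algebra of continuous endomorphisms of $E_n$. Embed $A_n$ in
$A_{n+1}$ by $f\mapsto f\oplus(f(x_n)\otimes1)$, and let $W$ be the inductive
limit. A nonzero element of $A_m$ becomes nowhere vanishing, and hence full, in
some $A_n$. So $W$ is simple. It has a tracial state because every $A_n$ does.
Write $X_n=X\times Y_n$. As $Y_n$ has only even cells,
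$K_1(A_n)\cong K^1(X)\otimes K^0(Y_n)$, which gives the last assertion.

Suppose that $a$ is properly completable over $W$. Then, for some $n$, it is the
first column of a matrix $g\in\GL_k(A_n)$ with $[g]=0$ in $K_1(A_n)$. Thus $g$ is
an automorphism of the bundle
\[
V=E_n^{\oplus k}=\theta^{\oplus k}\oplus\xi,\qquad
\xi=\bigoplus_{j<n}\zeta_j^{\oplus2^jk},
\]
of rank $N=2^nk$. Each function $f\in C(X)$ acts on the summand $\theta$ of $E_n$
as multiplication by $f$. So $g$ maps the nowhere vanishing section $s_0=(e_1,0)$
to $s_1=(a,0)$, where $e_1$ is the first basis vector of $\mathbb C^k$. Let
\[
\delta\in H^{2N}\big(X_n\times[0,1],\,X_n\times\{0,1\}\big)\cong H^{2N-1}(X_n)
\]
be the Euler class of $V$ relative to the sections $s_0$ and $s_1$ at the two
ends. The corresponding class for $\theta^{\oplus k}$ is $\pm a^*\iota$, and the
Euler class $e(\xi)$ generates the top cohomology of $Y_n$. By the product
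formula for Euler classes and the K\"unneth theorem,
\[
\delta=\pm\,a^*\iota\times e(\xi)\neq0.
\]

Gluing the two ends by $g$ gives a bundle $V_g$ over $X_n\times S^1$, and $s_0$
and $s_1$ glue to a section over $X_n\times\{\mathrm{pt}\}$. So $c_N(V_g)$ is the
image of $\delta$ under the injective map
\[
H^{2N}(X_n\times S^1,\,X_n\times\{\mathrm{pt}\})\longrightarrow
H^{2N}(X_n\times S^1),
\]
and it is nonzero. On the other hand, $[g]=0$ implies that $V_g$ is stably
isomorphic to the pullback of $V$. Since $V$ has a nowhere vanishing section,
$c_N(V_g)=0$. This is a contradiction.
\end{proof}

\begin{example}\label{space}
There is a pair $(X,a)$ as in Proposition~\ref{seed} with $k=4$ and $K^1(X)=0$.
Let $\beta$ be a rank three bundle over $S^6$ whose reduced class generates
$\widetilde K^0(S^6)$. By Bott's theorem (see~\cite{hus}), $c_3(\beta)$ is twice
a generator of $H^6(S^6)$. Let $f:S^6\to Y$ classify $\beta$, where $Y$ is a
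finite-dimensional Grassmannian of complex $3$-planes. Put $X=Y\cup_fe^7$, and
let $a:X\to X/Y=S^7$ be the quotient map.

The Chern classes of the tautological bundle generate the ring $H^*(Y)$, so
$f^*H^6(Y)=2H^6(S^6)$. As $Y$ has only even cells, it follows that
$H^7(X)\cong\mathbb Z/2\mathbb Z$, with generator $a^*\iota$. Moreover, in the
exact sequence
\[
\widetilde K^0(Y)\xrightarrow{\,f^*\,}\widetilde K^0(S^6)\longrightarrow K^1(X)
\longrightarrow K^1(Y)=0
\]
the first map is onto. Hence $K^1(X)=0$.
\end{example}

\subsection{Multiplier and corona algebras}
The following lemma connects multiplier algebras with columns whose entries are
normal.

\begin{lemma}\label{normal}
Let $S$ be a unital $C^*$-algebra such that $\Mult(S\otimes\K)$ has real rank
zero. Then every normal element of $S$ is a limit of invertible elements.
\end{lemma}
\begin{proof}
Write the element as $x=h+il$, with $h$ and $l$ commuting and self-adjoint, and
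let $\varepsilon>0$. Put $J=\overline{l_+Sl_+}$. By (R1) and (R3), $\Mult(J)$ has
real rank zero. Since $h$ commutes with $l_+$, it defines a self-adjoint
multiplier of $J$. This multiplier is within $\varepsilon$ of a real linear
combination of orthogonal projections $q_1,\dots,q_r\in\Mult(J)$ with sum $1$.
Each $q_jJq_j$ is hereditary in $\Mult(J)$, so it has an approximate unit of
projections. Taking $q$ to be a sum of such projections, one for each $j$, we
obtain a projection $q\in J$ which commutes with every $q_j$ and satisfies
\[
\|(1-q)l_+\|\leq\varepsilon,\qquad ql_-=0,\qquad\|qh-hq\|\leq2\varepsilon.
\]
Let $s=2q-1$. Then $sl=|l|-2(1-q)l_+$, and
\[
-is\,(x+5i\varepsilon s)=-ish+sl+5\varepsilon.
\]
The real parts of $-ish$ and of $sl$ are both at least $-2\varepsilon$. So the
right-hand side has real part at least $\varepsilon$ and is invertible. Hence
$x+5i\varepsilon s$ is invertible.
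\end{proof}

\begin{theorem}\label{bpthm}
There is a separable, simple, unital, stably finite $C^*$-algebra $S$ of real
rank zero, with $K_1(S)=0$, such that neither $\Mult(S\otimes\K)$ nor
$\Mult(S\otimes\K)/(S\otimes\K)$ has real rank zero. Thus {\upshape(BP1)} and
{\upshape(BP2)} both fail for the separable simple algebra $S\otimes\K$.
\end{theorem}
\begin{proof}
Take $X$ and $a=(a_1,\dots,a_4)^t$ from Example~\ref{space}, then $W$ from
Proposition~\ref{seed} and $S$ from Theorem~\ref{embed}. Then $K_1(S)=0$, and $S$
is stably finite because it is simple and has a tracial state. The column $a$ is
not properly completable over $S$. As $K_1(S)=0$, it is not the first column of
any matrix in $\GL_4(S)$.

Suppose that $\Mult(S\otimes\K)$ has real rank zero. The element $a_1\in C(X)$ is
normal, so by Lemma~\ref{normal} there are columns $a'=(a_1',a_2,a_3,a_4)^t$
arbitrarily close to $a$ with $a_1'$ invertible in $S$. Such a column is the
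first column of an invertible lower triangular matrix. By Lemma~\ref{lift},
$a=wa'$ for some $w\in\GL_4(S)$ once $a'$ is close enough to $a$. So $a$ is the
first column of an invertible matrix, a contradiction.

Finally, $S\otimes\K$ has real rank zero and trivial $K_1$. If its corona algebra
had real rank zero, then by (R2) so would its multiplier algebra.
\end{proof}

\begin{example}
The normal element $a_1\in S$ in the above proof is not a limit of invertible
elements, and hence not a limit of elements with finite spectrum. Its spectrum is
the closed unit disc, so there is no index obstruction. Thus a simple algebra of
real rank zero need not have the property weak (FN) studied in~\cite{lin96,fr}.
\end{example}

\subsection{The range of $\GL_n$ in $K_1$}
We finish with Zhang's conjecture, which is disproved by the case $n=1$ of the
following theorem.

\begin{theorem}\label{zthm}
For every $n\geq1$ there is a separable, simple, unital, stably finite
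$C^*$-algebra $S$ of real rank zero such that $\GL_n(S)\to K_1(S)$ is not
surjective.
\end{theorem}
\begin{proof}
Let $k=n+1$ and $X=S^{2n+1}$, and let $g:X\to U(k)$ generate $\pi_{2n+1}(U(k))$.
By Bott's theorem (see~\cite{hus}), its first column $a:X\to S^{2n+1}$ has degree
$\pm n!\neq0$. Take $W$ from Proposition~\ref{seed} and $S$ from
Theorem~\ref{embed}. If $[g]=[v]$ in $K_1(S)$ for some $v\in\GL_n(S)$, then
$g\,(1\oplus v^{-1})$ would properly complete $a$ over $S$, which is impossible.
\end{proof}

\begin{example}
For $n=1$, the matrix $g$ is
\[
\begin{pmatrix}z_1&-\overline z_2\\z_2&\overline z_1\end{pmatrix}
\in\GL_2(C(S^3))\subseteq\GL_2(S).
\]
It cannot be diagonalized over $S$ by elementary row and column operations, since
its $K_1$-class would then be that of a unit of $S$. Unital $C^*$-algebras of
real rank zero are exchange rings~\cite[Theorem~7.2]{agop}. So the separativity
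hypothesis cannot be removed from the theorem of~\cite{agor} that invertible
matrices over a separative exchange ring admit such a diagonalization.
\end{example}

\begin{remark}
Cuts are full free constructions, and we do not claim that the algebras $S$ are
nuclear or exact. Our results therefore do not decide these conjectures for
simple nuclear algebras.
\end{remark}

\end{document}
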